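\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\tr}{\textnormal{tr}}
\newcommand{\ric}{\textnormal{Ric}}
\newcommand{\Rm}{\textnormal{Rm}}
\newcommand{\bric}{\overline{\textnormal{Ric}}}
\newcommand{\bRm}{\overline{\textnormal{Rm}}}
\newcommand{\vol}{\textnormal{Vol}}
\newcommand{\id}{\textnormal{id}}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CC}{\mathbb{C}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Ricci flow and canonical surgery on K\"ahler surfaces}
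\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the continuation of the Ricci flow past a non-collapsed finite time singularity of a compact K\"ahler surface. We show that the K\"ahler-Ricci flow on the blown-down surface is the only smooth continuation with scalar curvature bounded below, among Ricci flows on closed four-manifolds of arbitrary topology. In particular, the K\"ahler condition survives the singularity. We also show that Riemannian surgeries with arbitrary small caps, subject to the same scalar curvature bound, either become singular again at once or converge to the K\"ahler-Ricci flow. As an application, the existence time of the Ricci flow on a closed four-manifold is continuous at every K\"ahler metric.
\end{abstract}

\maketitle

{\footnotesize \tableofcontents}

\section{Introduction}

Perelman \cite{P1, P2} continued the Ricci flow
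\begin{equation}\label{rf}
\frac{\partial}{\partial t} g=-2\ric(g)
\end{equation}
on a $3$-manifold past its singularities by surgery. He expected the flows with surgery to converge to a canonical flow as the surgery scale tends to zero. This was confirmed by Kleiner-Lott \cite{KL} and Bamler-Kleiner \cite{BK}. In dimension five and higher, Angenent and Knopf \cite{AK} found shrinking solitons with many different continuations.

A K\"ahler solution has a distinguished continuation, the weak K\"ahler-Ricci flow of Song and Tian \cite{ST}. Its basic local model is due to Feldman, Ilmanen and Knopf \cite{FIK}: a shrinking soliton on the blow-up of $\CC^n$ becomes a cone, from which an expanding soliton of Cao \cite{Cao} emerges. The uniqueness of such continuations is among the questions raised in \cite{FIK}. Pluripotential theory compares K\"ahler solutions with each other, but it says nothing about other solutions of (\ref{rf}). The distinction is real, since Bamler, Chen and Conlon \cite{BCC} have constructed a non-K\"ahler expanding soliton coming out of a K\"ahler cone of real dimension four. We are thus led to the following problem. \emph{If a Ricci flow is K\"ahler up to its singular time, must it continue as the K\"ahler-Ricci flow?} We give a positive answer for compact surfaces, among smooth continuations with scalar curvature bounded below.

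Let $X$ be a compact K\"ahler surface and let $g_X(t)$, $t\in[-T,0)$, be a K\"ahler solution of (\ref{rf}) that becomes singular at $t=0$. We assume that the singularity is non-collapsed, i.e., the volume does not tend to zero. By Song and Weinkove \cite{SW1, SW2}, there is a blow-down $\pi:X\to Y$ of disjoint $(-1)$-curves $E_1,\dots,E_m$ to points $y_1,\dots,y_m$ of a K\"ahler surface $Y$, with the following properties.
\begin{itemize}
\item As $t\to 0^-$, $g_X(t)$ converges locally smoothly to a K\"ahler metric $g_0$ on $Y^\circ=Y\setminus\{y_1,\dots,y_m\}$.
\item There is a maximal smooth K\"ahler solution $g_Y(t)$ of (\ref{rf}) on $Y$ for $t\in(0,T')$, with potentials bounded near $t=0$, which converges to $g_0$ in $C^\infty_{loc}(Y^\circ)$ as $t\to0^+$.
\end{itemize}

\begin{definition}\label{defcont}
A {\bf smooth continuation} of $g_X$ is a Ricci flow $g(t)$, $t\in(0,\delta]$, on a closed connected $4$-manifold $M$, with a continuous map $\varpi:M\to Y$ which is a diffeomorphism over $Y^\circ$, such that as $t\to0$,
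$$\varpi_*g(t)\to g_0 \textnormal{ in } C^\infty_{loc}(Y^\circ), \qquad \vol(M,g(t))\to\vol(Y^\circ,g_0).$$
\end{definition}

Our first main result is the following.

\begin{theorem}\label{main1}
Let $(M,g(t),\varpi)$ be a smooth continuation of $g_X$ whose scalar curvature is bounded below. Then $\varpi$ is a diffeomorphism and $g(t)=\varpi^*g_Y(t)$ for all $t$. In particular, $g(t)$ is K\"ahler.
\end{theorem}

The manifold $M$ need not be orientable and the fibres $\varpi^{-1}(y_j)$ are arbitrary. We assume no upper curvature bound, no Ricci lower bound and no non-collapsing. A lower scalar curvature bound is preserved both by the flow and by Perelman's surgery, and we will see that $g_Y$ satisfies one. The theorem can be applied at each successive singular time until the volume collapses or the minimal model is reached.

Theorem \ref{main1} follows from a convergence theorem for surgeries of a very general kind.

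\begin{definition}\label{defsurg}
Let $Y_i\subset Y^\circ$ be complements of small balls around $y_1,\dots,y_m$, exhausting $Y^\circ$. Let $M_i$ be a closed connected manifold obtained by attaching a compact manifold, called a cap, to each boundary sphere of $Y_i$. Smooth metrics $g_i$ on $M_i$ form a {\bf sequence of surgeries} if
\begin{enumerate}
\item $g_i\to g_0$ in $C^\infty_{loc}(Y^\circ)$;
\item $\vol(M_i,g_i)\to\vol(Y^\circ,g_0)$;
\item the scalar curvature of $g_i$ is bounded below independently of $i$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main2}
Let $(M_i,g_i)$ be a sequence of surgeries. Suppose that the Ricci flows $g_i(t)$ starting from $g_i$ exist on $[0,\delta]$ for some $\delta>0$ independent of $i$. Then the following holds.
\begin{enumerate}
\item For large $i$, every cap is diffeomorphic to the standard $4$-ball.

\medskip

\item On any compact subinterval of $[0,T')$, the flow $g_i(t)$ exists for all large $i$.

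\medskip

\item There are diffeomorphisms $\Psi_i:Y\to M_i$, converging to the identity locally uniformly on $Y^\circ$, such that $\Psi_i^*g_i(t)\to g_Y(t)$ in $C^\infty_{loc}(Y\times(0,T'))$.
\end{enumerate}
\end{theorem}

So the outcome of the surgery does not depend on the caps. The only alternative is that a new singularity forms within a time tending to zero, and this must happen if the caps are not standard balls.

One may also leave the exceptional curves in place and perturb the metric. Let $\mathcal T(g)\in(0,\infty]$ be the maximal existence time of the Ricci flow starting from $g$.

\begin{theorem}\label{main3}
On the space of all Riemannian metrics on a closed $4$-manifold, with the $C^\infty$ topology, the function $\mathcal T$ is continuous at every K\"ahler metric.
\end{theorem}

Let us describe the earlier work. Conlon, Hallgren and Ma \cite{CHM}, together with \cite{CCD}, showed that the singularity of $g_X$ is of Type I and is modelled on the shrinker of \cite{FIK}. We use this result. Chen, Hallgren and Lavoyer \cite{CHL1, CHL2} showed that $g_Y$ is of Type I and described its emergence by Cao's expander. Uniqueness of K\"ahler flows out of cones is studied in \cite{Ch}. On the Riemannian side, Gianniotis and Schulze \cite{GS} constructed flows out of nonnegatively curved conical singularities. Naff and Ozuch \cite{NO} proved that the shrinker is linearly stable. Kim and Ozuch \cite{KO} study the persistence of the blow-down under Riemannian perturbations and continue the perturbed flows by \cite{GS}. Their work is closely related to the non-collapsed case of Theorem \ref{main3}, for which we give a proof without spectral analysis.

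The closest uniqueness theorems are those of Flower, Lee and Schulze \cite{FLS}. There both flows satisfy $|\Rm|\le C/t$ and a lower bound on their sectional or complex sectional curvatures. The proof produces a $1$-Lipschitz map between the flows by the harmonic map heat flow, building on Bamler-Brendle \cite{BB}, and then compares volumes. We also use a $1$-Lipschitz map, with Cao's expander as the target. It bounds the volume of the unknown flow from below. The main difficulty is the upper bound, because nothing is known about the curvature of that flow except $R\geq -C$. We obtain it from a differential Harnack inequality that compares the scalar curvatures of the two flows (Proposition \ref{harnack}). The volume excess then grows at a rate strictly slower than the scaling rate $t^2$, because the scalar curvature of the expander is at most $(2\sqrt2-2)/t$ and $2\sqrt2-2<1$. Bamler's $\epsilon$-regularity theorem \cite{B} turns small volume excess into smooth closeness, and a contraction estimate finishes the proof.

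Throughout the paper, $\Box=\partial_t-\Delta$, and $\Rm(a,b,b,a)$ is the sectional curvature of an orthonormal pair $a,b$.

\section{Local models}

\subsection{The cone and the expanding soliton}

Let $\mu=\sqrt2$. Write the round metric of $S^3$ as $\eta^2+g_{FS}$, where $\eta$ is the Hopf contact form. As $t\to0^-$, the flow of the shrinker of \cite{FIK} converges, away from its exceptional curve, to the cone
$$g_C=dr^2+r^2\left(\mu^{-2}\eta^2+\mu^{-1}g_{FS}\right),\qquad R(g_C)=8(\mu-1)r^{-2}.$$
For a tensor $T$ on a region of the cone, we write $T=\OO(\epsilon)$ if $r^l|\nabla^lT|\le C_l\epsilon$ for each $l$. For a map $F$, the notation $F-\id=\OO(\epsilon)$ has the same scale invariant meaning.

Cao's expander \cite{Cao} with this asymptotic cone is the metric on $N=\CC^2$ given by
$$\bar g=\frac{dx^2}{q}+\frac{4q}{\mu^2}\eta^2+\frac{4x}{\mu}g_{FS},\qquad q=x+2(\mu-1)b(x),\qquad b(x)=1-\int_0^1e^{-xs}ds,$$
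where $x\geq0$ vanishes at the origin $o$. It has nonnegative sectional curvature and satisfies $\ric+\frac12\bar g=\nabla^2x$. The Ricci eigenvalues are $(\mu-1)b'$ and $(\mu-1)b/x$, each with multiplicity two, and the scalar curvature is $2(\mu-1)(1-b)$. Note that $b$ is concave and $b'(0)=1/2$.

Let $\Phi_t$ be generated by $-t^{-1}\nabla x$ with $\Phi_1=\id$. Then $\bar g(t)=t\Phi_t^*\bar g$ is a Ricci flow, and
\begin{equation}\label{modelcurv}
0\le \bric\le \frac{\bar R}2\,\bar g(t),\qquad \bric\le\frac{\mu-1}{2t}\,\bar g(t),\qquad \bar R\le\frac{2(\mu-1)}{t}<\frac5{6t}.
\end{equation}
The function $\psi=t\,x\circ\Phi_t$ satisfies
\begin{equation}\label{psi}
\nabla^2\psi=t\,\bric+\tfrac12\bar g(t)\geq0,\qquad \Delta\psi\le2\mu,\qquad \Box\psi=-2\mu,\qquad -1\le\partial_t\psi\le0 .
\end{equation}
We identify $N\setminus\{o\}$ with the cone by setting $r^2/4=\lim_{t\to0}\psi$. Then
$$r^2/4-t\le\psi\le r^2/4,\qquad \bar g(t)-g_C=\OO(t/r^2)\ \textnormal{ for } r\geq\sqrt t,$$
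and $\bar R$ is uniformly equivalent to $(t+r^2)^{-1}$.

The vector field $Z=\nabla\psi/t$ satisfies the soliton identities
\begin{equation}\label{solid}
\begin{gathered}
\nabla Z=\bric+\frac{\bar g(t)}{2t},\qquad \partial_t\bric=-\mathcal L_Z\bric,\qquad \nabla\bar R=-2\bric(Z),\\
\nabla_i\bar R_{jl}-\nabla_j\bar R_{il}=\bRm(e_i,e_j,Z,e_l).
\end{gathered}
\end{equation}

\subsection{The metric at the singular time}

The next lemma is a standard consequence of \cite{CHM, CCD}. Finer descriptions can be found in \cite{CHL2, KO}.

\begin{lemma}\label{conical}
Each $y_j$ has a punctured neighborhood diffeomorphic to a region $\{0<r<r_0\}$ of the cone, on which $r^l|\nabla^l(g_0-g_C)|\to0$ as $r\to0$ for every $l$. Moreover,
$$\lim_{t\to0^-}\vol(X,g_X(t))=\vol(Y^\circ,g_0)=\lim_{t\to0^+}\vol(Y,g_Y(t)).$$
\end{lemma}

\begin{proof}
Fix $p\in E_j$ and let $\lambda\to0$ along any sequence. By \cite{CHM, CCD, EMT}, a subsequence of the flows $\lambda^{-2}g_X(\lambda^2t)$, based at $p$, converges smoothly for $t<0$ to the flow of the shrinker. Pseudolocality \cite[Theorem 10.3]{P1} and Shi's estimates \cite{Shi} extend the convergence up to $t=0$ on compact sets disjoint from the exceptional curve of the shrinker. Hence for every small $\lambda$, the metric $\lambda^{-2}g_0$ contains a long annulus close to $g_C$.

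The curvature is unbounded near each point of $E_j$ \cite{CT}, so these annuli miss $E_j$ and enclose it. At time $-\lambda^2$, the region enclosed by the sphere $\{r=1\}$ of such an annulus has diameter $O(\lambda)$ and volume $O(\lambda^4)$. Its image in $Y$ shrinks to $y_j$ by the parabolic Schwarz lemma \cite{SW1}. Its volume remains $O(\lambda^4)$ until $t=0$, because the scalar curvature is bounded below. This gives the first equality. The second follows because the two limits are the same intersection number.

Finally, the transition maps between the annuli at consecutive dyadic scales approach isometries of the cone. After composing with isometries, we can interpolate between these charts to obtain a single one.
\end{proof}

We next check that $g_Y$ belongs to the class in Theorem \ref{main1}. The argument is the semi-concavity estimate for parabolic Monge-Amp\`ere equations (cf. \cite{GLZ}), applied across the singular time.

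\begin{lemma}\label{scal}
The scalar curvature of $g_Y(t)$ is bounded below as $t\to0$.
\end{lemma}

\begin{proof}
Let $E=\cup E_j$, with defining section $s$ and $|s|\le1$. After rescaling time, $g_X$, $g_0$ and $g_Y$ form a smooth solution of $\partial_t\omega=-\ric(\omega)$ on $X\setminus E$ for $t$ near $0$. Fix a smooth volume form $\Omega$ on $X$. We can write
$$\omega(t)=\theta_t+\ddbar\varphi,\qquad \dot\varphi=\log(\omega^2/\Omega),$$
where $\theta_t$ is smooth on $X$ and affine in $t$, and $\varphi$ is smooth on $X$ for $t<0$. The potentials on $X$ and on $Y$ are bounded, and the pullback of a volume form on $Y$ is comparable to $|s|^2\Omega$. Therefore
$$\varphi=t_+\log|s|^2+O(1),\qquad t_+=\max(t,0).$$

For small $c>0$ the class $[\theta_0]-c[E]$ is K\"ahler. Hence there are $\delta\in(0,c/2)$, $C>0$ and $f\in C^\infty(X)$ such that $\underline\varphi=f+c\log|s|^2-Ct$ is a subsolution on $(X\setminus E)\times[-\delta,\delta]$. For small $h>0$, the concavity of $\log\det$ shows that $\varphi_h(t)=\frac12(\varphi(t+h)+\varphi(t-h))$ is a subsolution, and so is $(1-\epsilon)\varphi_h+\epsilon\underline\varphi$. Since $t_+$ is convex,
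$$(1-\epsilon)\varphi_h+\epsilon\underline\varphi-\varphi\le\epsilon(c-t_+)\log|s|^2+O(1),$$
which tends to $-\infty$ along $E$. We apply the maximum principle and let $\epsilon\to0$ to obtain
$$\varphi_h-\varphi\le\sup_X(\varphi_h-\varphi)|_{t=-\delta}\le Ch^2\qquad\textnormal{on } (X\setminus E)\times[-\delta,\delta].$$
Thus $\ddot\varphi\le 2C$. As $\ddot\varphi$ is a negative multiple of the scalar curvature, the lemma follows.
\end{proof}

\section{Comparison with the expanding soliton}

In this section, $(M,g(t))$ is any Ricci flow on a closed $4$-manifold for $t\in[1,\Theta]$. We consider the harmonic map heat flow
$$F:(M,g(t))\to(N,\bar g(t)),\qquad \partial_tF=\tau:=\tr_g\nabla dF .$$
Let $\lambda_1,\dots,\lambda_4$ be the singular values of $dF$, and let $f_1,\dots,f_4$ be a corresponding orthonormal frame of the target. We set
$$\|dF\|=\max_j\lambda_j,\qquad J=\prod_j\lambda_j,\qquad k=\sum_j(1-\lambda_j^2)f_j\otimes f_j .$$
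Thus $k(\xi,\xi)=|\xi|^2-|F^*\xi|^2$ for a covector $\xi$ on $N$. Barred curvature tensors are evaluated along $F$. For any function $\bar w(\cdot,t)$ on $N$,
\begin{equation}\label{chain}
\Box(\bar w\circ F)=(\Box\bar w)\circ F+\langle k,\nabla^2\bar w\rangle .
\end{equation}

The following lemma is known \cite{BB, FLS}.

\begin{lemma}\label{lip}
If $\|dF\|<1$ at $t=1$, then $F$ exists on $[1,\Theta]$ and $\|dF\|<1$ there. Furthermore,
$$\Box|dF|^2\le-2|\nabla dF|^2,\qquad \Box(\psi\circ F)\le0 .$$
\end{lemma}

\begin{proof}
Let $D_t$ be the time derivative in evolving orthonormal frames of $M$. The Bochner formula reads
$$\big((D_t-\Delta)F^*\bar g\big)(e,e)=-2|\nabla dF(e,\cdot)|^2-2\langle k,\bRm(dF(e),\cdot,\cdot,dF(e))\rangle .$$
The last term is nonpositive when $k\geq0$. So $\sup_M\|dF\|$ does not increase, and the gradient bound gives existence. Taking the trace gives the first inequality. The second follows from (\ref{psi}) and (\ref{chain}).
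\end{proof}

We now define two functions $v$ and $u$ on $M\times[1,\Theta]$ by
\begin{equation}\label{uv}
\Box v=\langle k,\bric\rangle,\quad v(\cdot,1)=0,\qquad\qquad \Box u=t^{-1}\langle k,\bric\rangle,\quad u(\cdot,1)\geq0 .
\end{equation}
Both are nonnegative. The next proposition is our main pointwise estimate. Its proof uses the quadratic expression of Hamilton's Harnack inequality \cite{H} on the target, in the spirit of the linear trace Harnack inequality of Chow and Hamilton \cite{ChH}.

\begin{proposition}\label{harnack}
Suppose that $\|dF\|<1$ and $u\geq\bar R-R+k^{-1}(\tau,\tau)$ at $t=1$. Then on $M\times[1,\Theta]$,
\begin{equation}\label{harn}
R-\bar R+2\partial_tv+u\geq0 .
\end{equation}
\end{proposition}

\begin{proof}
For $\xi\in F^*T^*N$ we define
$$\KK(\xi)=R-\bar R+2\partial_tv-2\xi(\tau)+|\xi|^2-|F^*\xi-dv|^2 .$$
We will show that $\KK+u\geq0$, and then (\ref{harn}) is obtained by taking $\xi=0$. At $t=1$ we have
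$$\KK(\xi)=R-\bar R+2\langle k,\bric\rangle-2\xi(\tau)+k(\xi,\xi)\geq-u .$$
Since $k>0$, $\KK(\xi)$ tends uniformly to infinity with $|\xi|$. If the claim fails, then for some $\epsilon>0$ the function $\KK+u+\epsilon t$ has a first zero $(p,t_0,\xi)$, with $t_0>1$. We derive a contradiction in three steps.

\medskip

\noindent{\it Step 1.} For a function $w$ on a Ricci flow, let $\QQ[w]=R-2\partial_tw-|\nabla w|^2$. We have
\begin{gather*}
\Box R=2|\ric|^2,\qquad \Box\partial_tw=\partial_t\Box w+2\langle\ric,\nabla^2w\rangle,\\
\Box|\nabla w|^2=-2|\nabla^2w|^2+2\langle\nabla w,\nabla\Box w\rangle .
\end{gather*}
Therefore
\begin{equation}\label{boxQ}
\Box\QQ[w]=2|\ric-\nabla^2w|^2-2(\partial_t+\nabla_{\nabla w})\Box w .
\end{equation}

Choose a smooth function $\bar w$ near $(F(p,t_0),t_0)$ such that at this point
$$d\bar w=\xi,\qquad \bar E:=\bric-\nabla^2\bar w=0,$$
and $\Box\bar w$ vanishes together with its first derivatives in space and time. This can be done with a Taylor polynomial in $t-t_0$. Put $w=\bar w\circ F-v$. Near $(p,t_0)$ we have the identity
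$$\KK(d\bar w)=\QQ[w]-\QQ[\bar w]\circ F .$$
Since $\xi$ minimizes $\KK$ on its fibre, at $(p,t_0)$ its dual vector is
\begin{equation}\label{xi}
\xi=\tau+dF(\nabla w).
\end{equation}

\medskip

\noindent{\it Step 2.} By (\ref{chain}) and (\ref{uv}), $\Box w=(\Box\bar w)\circ F-\langle k,\bar E\rangle$. From now on we compute at $(p,t_0)$. Since $\bar E=0$ there, (\ref{boxQ}) and (\ref{xi}) give
$$\Box\QQ[w]\geq2\langle k,(\partial_t+\nabla_\xi)\bar E\rangle .$$
Applying (\ref{boxQ}) on $N$ gives $\Box\QQ[\bar w]=0$, and so $\Box(\QQ[\bar w]\circ F)=\langle k,\nabla^2\QQ[\bar w]\rangle$. Hence
$$\Box\,\KK(d\bar w)\geq\langle k,H\rangle,\qquad H=2(\partial_t+\nabla_\xi)\bar E-\nabla^2\QQ[\bar w].$$

\medskip

\noindent{\it Step 3.} We calculate $H$ on $N$, omitting the bars. We use
\begin{eqnarray*}
\partial_t\nabla_i\nabla_jw&=&\nabla_i\nabla_j\partial_tw+(\nabla_iR_{jl}+\nabla_jR_{il}-\nabla_lR_{ij})\xi^l,\\
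\nabla_i\nabla_j|\nabla w|^2&=&2R_{il}R_{jl}+2\nabla_\xi\nabla_i\nabla_jw+2\Rm(e_i,\xi,\xi,e_j).
\end{eqnarray*}
The higher derivatives of $w$ cancel, and we are left with
\begin{eqnarray*}
\tfrac12H_{ij}&=&\left(\partial_tR_{ij}-\tfrac12\nabla_i\nabla_jR+R_{il}R_{jl}\right)\\
&&+\left(2\nabla_lR_{ij}-\nabla_iR_{jl}-\nabla_jR_{il}\right)\xi^l+\Rm(e_i,\xi,\xi,e_j).
\end{eqnarray*}
By (\ref{solid}),
$$\partial_tR_{ij}=-\nabla_ZR_{ij}-2R_{il}R_{jl}-\frac{R_{ij}}t,\qquad -\tfrac12\nabla_i\nabla_jR=Z^l\nabla_iR_{jl}+R_{il}R_{jl}+\frac{R_{ij}}{2t}.$$
So the first bracket equals $\Rm(e_i,Z,Z,e_j)-R_{ij}/2t$. Again by (\ref{solid}), the term linear in $\xi$ equals $-\Rm(e_i,\xi,Z,e_j)-\Rm(e_j,\xi,Z,e_i)$. Restoring the bars, we obtain
$$H=2\bRm(\cdot,\xi-Z,\xi-Z,\cdot)-t^{-1}\bric\geq-t^{-1}\bric .$$
It follows from (\ref{uv}) that $\Box(\KK(d\bar w)+u+\epsilon t)\geq\epsilon$ at $(p,t_0)$. This is impossible at a first zero.
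\end{proof}

\begin{corollary}\label{pointwise}
Under the assumptions of Proposition \ref{harnack},
$$\langle k,\bric\rangle\le\frac5{6t}(1-J),\qquad \bar RJ-R\le2\Delta v+\frac5{6t}(1-J)+u .$$
\end{corollary}

\begin{proof}
The numbers $a_j=\bric(f_j,f_j)/\bar R$ lie in $[0,1/2]$ and have sum $1$. Hence $\sum a_j\lambda_j^2\geq\prod\lambda_j^{2a_j}\geq J$, that is, $\langle k,\bric\rangle\le\bar R(1-J)$. Substituting $\partial_tv=\Delta v+\langle k,\bric\rangle$ in (\ref{harn}), we get
$$\bar RJ-R\le2\Delta v+\bar R(1-J)+u .$$
Both claims now follow from (\ref{modelcurv}).
\end{proof}

\section{Ricci flow out of the cone}

We now study the blow-ups of a sequence of surgeries.

\begin{definition}
A sequence of Ricci flows $g_i(t)$, $t\in[0,T_i]$, on closed connected $4$-manifolds $M_i$ is {\bf conical} if $T_i\to\infty$ and there are embeddings in $M_i$ of annuli $\{\rho_i\le r\le\rho_i^{-1}\}$ of the cone, with $\rho_i\to0$, such that
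\begin{enumerate}
\item $g_i(0)\to g_C$ smoothly on compact subsets of $\{r>0\}$;
\item the sphere $\{r=\rho_i\}$ bounds, on its inner side, a compact domain which misses the rest of the annulus and whose $g_i(0)$-volume tends to $0$;
\item $\liminf_i\min_{M_i}R(g_i(0))\geq0$.
\end{enumerate}
We write $\Omega_i(\rho)$ for the union of that domain and $\{\rho_i\le r\le\rho\}$.
\end{definition}

A fixed parabolic rescaling of a conical sequence is conical. By pseudolocality and Shi's estimates, there is a universal $A$ such that
\begin{equation}\label{pseudo}
g_i(t)-g_C=\OO(t/r^2)+o(1)
\end{equation}
on compact subsets of $\{r>0,\ r\geq A\sqrt t\}$, as $i\to\infty$. Here and below, the constants in $\OO$ do not depend on the sequence or on the compact set. How large $i$ must be may depend on both, and on the number of derivatives.

The goal of this section is the following proposition.

\begin{proposition}\label{blowup}
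There is a constant $A_1$ with the following property. Given a conical sequence, after passing to a subsequence, there are maps $G_i:M_i\to N$ such that for every sufficiently large $\rho$ and all large $i$,
\begin{enumerate}
\item $G_i$ embeds $\Omega_i(\rho)$ onto a standard ball, and $G_i^*\bar g(1)-g_i(1)$ tends to $0$ on $\Omega_i(\rho)$ with all derivatives;

\medskip

\item $G_i-\id=\OO(r^{-2})$ on $\{A_1\le r\le\rho\}$.
\end{enumerate}
\end{proposition}

\subsection{Volume estimates}

Fix a smooth nonincreasing function $\zeta_0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a large constant $L$ we set
$$\ell=\ell(t)=Lt^{8/15},\qquad \zeta=\zeta_0(r/\ell),$$
and regard $\zeta$ as a function on $N$. The radius $\ell$ grows slightly faster than $\sqrt t$, and this will make all boundary terms small.

\begin{proposition}\label{volume}
There are constants $A_1$, $L$ and $C$ such that the following holds for every conical sequence, every $\Theta>1$ and all large $i$. There is a harmonic map heat flow $F:M_i\times[1,\Theta]\to N$ with $\|dF\|<1$ such that
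\begin{enumerate}
\item $F-\id=\OO(r^{-1/2}+(t/r^2)^4)$ on $\{A_1\sqrt t\le r\le8\ell(\Theta)\}$;

\medskip

\item $r\circ F<\ell$ on $\Omega_i(\ell/2)$, and $F(\Omega_i(4\ell))$ contains $\{r\le3\ell\}$;

\medskip

\item $\displaystyle D(t):=\int_{\Omega_i(4\ell)}\zeta\circ F\,dV_{g_i(t)}-\int_N\zeta\,dV_{\bar g(t)}\le Ct^{28/15}.$
\end{enumerate}
\end{proposition}

\begin{proof}
All constants in the proof are independent of $\Theta$. We take $i$ so large that $R\geq-\Theta^{-1}$, and we write $g=g_i$.

\medskip

\noindent{\it Step 1. The initial map.} Let $\varrho=r+O(1)$ be the $\bar g(1)$-distance from $o$. Then
$$\bar g(1)=d\varrho^2+\phi_1(\varrho)^2\eta^2+\phi_2(\varrho)^2g_{FS},$$
where the $\phi_j$ are concave and $c\le\phi_j'\le1$ for some $c>0$. By (\ref{pseudo}) we can choose $\sigma_i\to\infty$ so slowly that $g(1)-\bar g(1)=\OO(r^{-2})$ on $\{A\le r\le20\sigma_i\}$.

Choose smooth functions $\beta$ and $\chi$ as follows. The function $\beta$ vanishes on $(-\infty,0]$, equals $s-1$ for $s\geq2$, and has $0\le\beta'\le1$. The function $\chi$ equals $1$ on $[0,1]$, vanishes on $[10,\infty)$, and has $-\frac12\le s\chi'(s)\le0$. In polar coordinates we define
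$$F(\varrho,\vartheta,1)=(f(\varrho),\vartheta),\qquad f(\varrho)=\chi(\varrho/\sigma_i)\,\beta(\varrho-B\sqrt\varrho).$$
We extend this by the constant $o$ outside $\{B^2\le\varrho\le10\sigma_i\}$ to obtain a smooth map on $M_i$.

With respect to $\bar g(1)$ on both sides, the singular values are $|f'|$ and $\phi_j(f)/\phi_j(\varrho)$. On the above annulus they are at most $1-cB\varrho^{-1/2}$, after decreasing $c$. We fix $B$ large enough to absorb the error $\OO(r^{-2})$. Then on the annulus
$$k\geq c\varrho^{-1/2},\qquad |\tau|\le C\varrho^{-1}.$$
For $4B^2\le\varrho\le\sigma_i$ we have $F-\id=\OO(r^{-1/2})$, and so $|\tau|\le Cr^{-3/2}$ and $|\bar R\circ F-R|\le Cr^{-5/2}$ there. Therefore we can choose $u(\cdot,1)$ satisfying the hypothesis of Proposition \ref{harnack}, with
\begin{equation}\label{uinit}
0\le u\le C\ \textnormal{ on } M_i,\qquad u\le Cr^{-5/2}\ \textnormal{ on }\{A\le r\le\sigma_i/2\}.
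\end{equation}
Let $F$, $v$ and $u$ evolve as in Section 3.

\medskip

\noindent{\it Step 2. Proof of (1) and (2).} Fix a point $p$ of the annulus with $r=r(p)\geq A_1\sqrt t$, and rescale by $r^{-2}$. Near $p$ both metrics then have uniformly bounded geometry up to time $t$, and $F(\cdot,1)$ has uniformly bounded derivatives. As long as $F(p,\cdot)$ stays near $p$, the bound $\|dF\|<1$ and local parabolic estimates control all derivatives of $F$ near $p$, up to the initial time. In particular, the speed of $F(p,\cdot)$ is bounded. The rescaled time interval has length at most $A_1^{-2}$, so these bounds persist if $A_1$ is large.

The pairs $(g,F)$ and $(\bar g,\id)$ solve the same system, and they differ by $\OO(r^{-1/2})$ at $t=1$. Their time derivatives at $t=1$ are given by the same expressions in the spatial derivatives. Taylor's theorem in $t$ gives (1).

We take $L\geq4A_1$. On $\{\ell(t)/4\le r\le8\ell(t)\}\times[1,t]$ we have $t/r^2\le Cr^{-1/8}$. Hence on this set
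\begin{equation}\label{collar}
F-\id=\OO(\ell^{-1/2}),\qquad |k|+|1-J|\le C\ell^{-1/2},\qquad|\tau|\le C\ell^{-3/2},
\end{equation}
where $\ell=\ell(t)$. For $L$ large, $F$ is an embedding of this annulus, close to the identity. Considering the degree modulo $2$, we see that $F(\Omega_i(4\ell))$ contains $\{r\le3\ell\}$.

On the parabolic boundary of $\Omega_i(\ell(t)/2)\times[1,t]$ we have $r\circ F\le0.6\,\ell$. Since $\psi\circ F$ is a subsolution, $(r\circ F)^2/4\le0.09\,\ell^2+t<\ell^2/4$ in the interior. This proves (2).

\medskip

\noindent{\it Step 3. Bounds for $v$ and $u$.} By (\ref{modelcurv}), (\ref{uv}) and (\ref{uinit}), we have $v\le\log t$ and $u\le C$ on all of $M_i$. On the set in (\ref{collar}) we have $\langle k,\bric\rangle\le C\ell^{-5/2}$. The usual Gaussian barrier bounds the influence of the lateral boundary of that set on $\{\ell/2\le r\le4\ell\}$ by $Ce^{-c\ell^2/t}$ times the supremum. Since $\ell^2/t=L^2t^{1/15}$, we conclude that at time $t$,
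\begin{equation}\label{uvcollar}
v\le Ct\,\ell^{-5/2},\qquad u\le C(1+\log t)\,\ell^{-5/2}\qquad\textnormal{on }\{\ell/2\le r\le4\ell\}.
\end{equation}

\medskip

\noindent{\it Step 4. Proof of (3).} In this step, integrals on $M_i$ are taken over $\Omega_i(4\ell)$, and $\hat\zeta=\zeta\circ F$. The function $\hat\zeta$ vanishes near the boundary of this domain. By (2), its derivatives are supported in $\{\ell/2\le r\le4\ell\}$, where
$$|\partial_t\hat\zeta|+|\Delta\hat\zeta|\le C/t,\qquad|\Delta\hat\zeta|\le C\ell^{-2}.$$
By (2) and the area formula,
\begin{equation}\label{area}
\int\hat\zeta(1-J)\le D,\qquad\int_N\zeta\bar R\le\int\hat\zeta\bar RJ .
\end{equation}

We differentiate $D$. By (\ref{collar}), the terms containing $\partial_t\zeta$ cancel up to $C\ell^{7/2}/t$, and the term containing $d\zeta(\tau)$ is at most $C\ell^{3/2}$. Both are at most $Ct^{13/15}$. Put $I=\int\hat\zeta u$. Then Corollary \ref{pointwise}, (\ref{uvcollar}) and (\ref{area}) give
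\begin{eqnarray*}
D'&\le&\int\hat\zeta(\bar RJ-R)+Ct^{13/15}\\
&\le&2\int v\,\Delta\hat\zeta+\frac5{6t}D+I+Ct^{13/15}\ \le\ \frac5{6t}D+I+Ct^{13/15}.
\end{eqnarray*}
In the same way,
\begin{eqnarray*}
I'&=&\int\hat\zeta\,\Box u+\int u(\partial_t+\Delta)\hat\zeta-\int Ru\hat\zeta\\
&\le&\frac5{6t^2}D+C(1+\log t)\frac{\ell^{3/2}}t+\frac I\Theta\ \le\ \frac5{6t^2}D+Ct^{-2/15}+\frac I\Theta .
\end{eqnarray*}
Hence the nonnegative quantity $\Xi=D+\frac65tI$ satisfies
$$\Xi'\le\left(\frac{11}{6t}+\frac1\Theta\right)\Xi+Ct^{13/15}.$$
The lower bound on $R$ bounds the volume of $\Omega_i(4L)$ at $t=1$ by a multiple of its volume at $t=0$. So $\Xi(1)\le C$. Since $11/6<28/15$, integration yields $\Xi\le Ct^{28/15}$ on $[1,\Theta]$.
\end{proof}

\subsection{Proof of Proposition \ref{blowup}}

For a closed $4$-dimensional Ricci flow, let $d\nu_s=K(\cdot,s)dV_s$ be the conjugate heat kernel measure based at $(p,1)$. The pointed Nash entropy is
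$$\NN_p(s)=-\int K\log K\,dV_s-2\log(4\pi(1-s))-2 .$$
We use the following results of Bamler \cite[Theorems 5.9, 6.1, 7.1, 8.1, 10.2 and Proposition 5.13]{B}. They hold for $s\in[1/2,1)$ when $R\geq-1$.
\begin{enumerate}
\item[(a)] $\NN_p(s)$ is nondecreasing in $s$, and $\NN_p(1/2)$ is uniformly Lipschitz in $p$ with respect to $g(1)$.
\item[(b)] A lower bound for the volume of $B_{g(1)}(p,1)$ gives a lower bound for $\NN_p(1/2)$.
\item[(c)] $K\le C(1-s)^{-2}e^{-\NN_p(s)}$ and $\int|\nabla K|^2K^{-1}dV_s\le C(1-s)^{-1}$.
\item[(d)] There is $\epsilon_0>0$ such that if $\NN_p(s)\geq-\epsilon_0$, then the flow has bounded curvature and is non-collapsed on a backward parabolic neighborhood of $(p,1)$. The size and the bounds depend only on $1-s$.
\end{enumerate}

\medskip

\noindent{\it Step 1.} For each $\Theta$ we apply Proposition \ref{volume} to the conical sequence $\Theta g_i(t/\Theta)$ and scale back. Letting $\Theta=\Theta_i\to\infty$ slowly, we obtain harmonic map heat flows $F_i$ on $M_i\times[1/2,1]$ with $\|dF_i\|<1$. The rescaled radii $\ell$ tend to infinity, and the rescaled excess is at most $C\Theta_i^{-2/15}$. We put $G_i=F_i(\cdot,1)$. Then (2) of Proposition \ref{blowup} follows from (1) of Proposition \ref{volume}.

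Let $n(z)$ be the number of preimages of $z$ in $\Omega_i(4\ell)$, so $n\geq1$ on the support of $\zeta$. The area formula gives
$$D=\int\hat\zeta(1-J)+\int_N\zeta(n-1).$$
Hence there are domains $U_i=\Omega_i(r_i)$, with $r_i\to\infty$, such that uniformly in $t\in[1/2,1]$,
\begin{equation}\label{almost}
\int_{U_i}(1-J)\,dV\to0,\qquad \vol\{p\in U_i:\ n(F_i(p))\geq2\}\to0 .
\end{equation}
In particular $\int_{U_i}\tr\,k\,dV\to0$, because $\tr\,k\le8(1-J)$.

Fix a point $p_*$ of the cone with $r(p_*)=2A_1$. Let $p_i\in M_i$ be any points at bounded $g_i(1)$-distance from $p_*$, and let $K_i$ and $\nu^i_s$ be based at $(p_i,1)$. By (a), (b) and (c), $K_i\le C(1-s)^{-2}$. We may assume that $G_i(p_i)\to z\in N$. Let $\bar K$, $\bar\nu_s$ and $\bar\NN_z$ be the corresponding objects for $\bar g$, based at $(z,1)$.

\medskip

\noindent{\it Step 2.} We claim that for each $s\in[1/2,1)$,
\begin{equation}\label{weak}
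\nu^i_s(U_i)\to1,\qquad (F_i)_*(\nu^i_s|_{U_i})\to\bar\nu_s\ \textnormal{ weakly}.
\end{equation}
Let $\chi_i$ be a radial cutoff supported in $U_i$ and equal to $1$ on $\Omega_i(r_i/2)$. Its gradient and Laplacian tend to $0$ uniformly. Let $\varphi$ be the bounded solution of the heat equation on $N\times[s,1]$ whose initial value is either $1$ or a smooth compactly supported function. By (\ref{chain}),
$$\frac d{dt}\int\chi_i\,\varphi\circ F_i\,d\nu^i_t=\int\chi_i\langle k,\nabla^2\varphi\rangle\,d\nu^i_t+o(1).$$
The right side is uniformly bounded. It tends to $0$ for each $t<1$, by (\ref{almost}) and the bound on $K_i$. Integrating over $[s,1]$ gives
$$\int\chi_i\,\varphi\circ F_i\,d\nu^i_s\to\varphi(z,1)=\int\varphi\,d\bar\nu_s,$$
and the claim follows.

\medskip

\noindent{\it Step 3.} By Lemma \ref{lip}, $\int_{1/2}^1\int|\nabla dF_i|^2d\nu^i_s\,ds\le2$. Also $\bar\NN_z(s)\to0$ as $s\to1$. By Fatou's lemma we can fix $s$, and pass to a subsequence, so that
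$$\bar\NN_z(s)>-\epsilon_0/2,\qquad\int|\nabla dF_i|^2d\nu^i_s\le C .$$
At this time $s$ we define a function on $N$ by
$$\kappa_i(z')=\sum_{p\in U_i,\ F_i(p)=z'}K_i(p)J(p).$$
By (\ref{almost}) and (\ref{weak}), $\kappa_i\to\bar K$ weakly.

Let $W$ be a compactly supported vector field on $N$. We regard the signed Jacobian $\det dF_i$ as a section of the orientation bundle of $M_i$. By Stokes' theorem and (c), for large $i$,
\begin{eqnarray*}
\int_N\kappa_i\,\textnormal{div}\,W&=&\int_{U_i}K_i\det dF_i\ d\big(F_i^*(\iota_WdV_{\bar g})\big)\\
&\le&C\sup|W|\int\big(|\nabla K_i|+K_i|\nabla dF_i|\big)dV\ \le\ C\sup|W| .
\end{eqnarray*}
So $\kappa_i$ is locally bounded in $BV$, and therefore $\kappa_i\to\bar K$ in $L^1_{loc}$.

By (\ref{almost}), outside a subset of $U_i$ of volume $o(1)$, the map $F_i$ is injective and $J=1-o(1)$. As $K_i$ is bounded, for every ball $B\subset N$ we obtain
$$\int_{U_i\cap F_i^{-1}(B)}K_i\log K_i\,dV\to\int_B\bar K\log\bar K\,dV .$$
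On the rest of $M_i$ we use $K_i\log K_i\le CK_i$. By (\ref{weak}), the $\nu^i_s$-measure of this set tends to $1-\bar\nu_s(B)$. Letting $B$ exhaust $N$, we conclude that
$$\liminf_i\NN_{p_i}(s)\geq\bar\NN_z(s)>-\epsilon_0 .$$

\medskip

\noindent{\it Step 4.} The points $p_i$ were arbitrary. So (d) gives uniform curvature and non-collapsing bounds near each ball $B_{g_i(1)}(p_*,\rho)$, on a short time interval depending on $\rho$. Parabolic estimates then bound all derivatives of the curvature and of $G_i$ at $t=1$. A subsequence of $(M_i,g_i(1),p_*,G_i)$ converges smoothly to a complete connected manifold with a map to $(N,\bar g(1))$. By (\ref{almost}) this map is a local isometry. Since $N$ is simply connected, it is an isometry.

For large $\rho$, the image of the sphere $\{r=\rho\}$ under $G_i$ is $C^1$-close to the sphere $\{r=\rho\}$ of $N$, so it bounds a standard ball. For large $i$, this ball corresponds under $G_i$ to a compact domain in $M_i$ which is bounded by $\{r=\rho\}$ and lies on its inner side. As $\Omega_i(\rho)$ is connected, it coincides with this domain. This proves (1). \qed

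\section{Ricci flow through the blow-down}

We extend the functions $r$ of Lemma \ref{conical} to a function on $Y$ which is positive on $Y^\circ$. Let $g_i(t)$ be as in Theorem \ref{main2}. By pseudolocality, after increasing $A$, for each fixed small $t>0$ and all large $i$,
\begin{equation}\label{outer}
g_i(t)-g_0=\OO(t/r^2),\qquad g_Y(t)-g_0=\OO(t/r^2)\qquad\textnormal{on }\{r\geq A\sqrt t\}.
\end{equation}

Suppose that $t_j\to0$ and that $i(j)\to\infty$ sufficiently fast. By Lemma \ref{conical} and Definition \ref{defsurg}, the flows $t_j^{-1}g_{i(j)}(t_jt)$ form a conical sequence at each of the points $y_1,\dots,y_m$. By Lemmas \ref{conical} and \ref{scal}, so do the flows $t_j^{-1}g_Y(s_j+t_jt)$, if $s_j\to0$ sufficiently fast. Thus Proposition \ref{blowup} applies to both families.

\subsection{A contraction estimate}

\begin{lemma}\label{ref}
There are $t_*>0$ and $C_0$ such that for $t\in(0,t_*]$, the function $S=R(g_Y)+C_0$ is uniformly equivalent to $(t+r^2)^{-1}$. Moreover, the curvature of $g_Y(t)$ satisfies $|\nabla^l\Rm|\le C_lS^{1+l/2}$ and
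$$4\Rm(h,h)\le\frac9{10t}|h|^2$$
for all symmetric $2$-tensors $h$. Here $\Rm(h,h)=\sum_{a,b}K_{ab}h_ah_b$, where the $h_a$ are the eigenvalues of $h$ and the $K_{ab}$ are the sectional curvatures in an eigenbasis.
\end{lemma}

\begin{proof}
On $\{r\geq\rho\sqrt t\}$, for a large fixed $\rho$, everything follows from (\ref{outer}) and Lemma \ref{conical}. On the remaining region, Proposition \ref{blowup} shows that $t^{-1}g_Y(t)$ approaches $\bar g(1)$ as $t\to0$. For $\bar g(1)$ we have $K_{ab}\geq0$, and so by (\ref{modelcurv}),
$$4\bRm(h,h)\le4\sum_{a,b}K_{ab}h_a^2\le2(\mu-1)|h|^2<\tfrac56|h|^2. \qedhere$$
\end{proof}

The next estimate measures a perturbation against the scalar curvature, as in \cite{AC, DL, BK}.

\begin{proposition}\label{contract}
There are $\epsilon_1>0$ and $C_l$ with the following property. Let $0<t_0<t_*$, and let $\tilde g$ be a smooth metric on $Y$ with
\begin{equation}\label{close}
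|\tilde g-g_Y(t_0)|\le\epsilon_1\big(t_0S(\cdot,t_0)\big)^{3/4}.
\end{equation}
Then the Ricci-DeTurck flow $\tilde g(t)$ with background $g_Y(t)$ and initial value $\tilde g$ exists on $[t_0,t_*]$, and $h=\tilde g(t)-g_Y(t)$ satisfies
$$|\nabla^lh|\le C_l(t_0/t)^{1/4}(t-t_0)^{-l/2}.$$
\end{proposition}

\begin{proof}
Norms and derivatives are taken with respect to $g_Y(t)$. Let $\tilde\Box=\partial_t-\tilde g^{ab}\nabla_a\nabla_b$. As long as $|h|$ is small, the flow continues \cite{Shi, Si}, and
$$\tilde\Box|h|^2\le-(2-C|h|)|\nabla h|^2+4\Rm(h,h)+C|\Rm||h|^3 .$$
Since $\Box S\geq0$ and $|\nabla^2S|\le CS/t$, the function $P=tS^{3/2}$ satisfies
$$\tilde\Box P\geq P\left(\frac{1-C|h|}t-\frac34(1+C|h|)\frac{|\nabla S|^2}{S^2}\right).$$
At a positive spatial maximum of $|h|^2/P$ we have
$$|\nabla h|^2\geq\big|\nabla|h|\big|^2=\frac9{16}|h|^2\frac{|\nabla S|^2}{S^2}.$$
By Lemma \ref{ref}, at such a point
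$$P\,\partial_t\frac{|h|^2}P\le|h|^2\left(\frac{-\frac1{10}+C|h|}t+\Big(-\frac38+C|h|\Big)\frac{|\nabla S|^2}{S^2}\right)\le0 .$$
Hence $|h|^2\le\epsilon_1^2t_0^{1/2}\,tS^{3/2}\le C\epsilon_1^2(t_0/t)^{1/2}$. If $\epsilon_1$ is small, then $|h|$ stays small up to $t_*$. The bounds for $l\geq1$ follow from interior parabolic estimates at scale $\sqrt{t-t_0}$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

We first show that for every sufficiently small $t_0$ and all large $i$, there is a diffeomorphism $\Phi:Y\to M_i$ such that $\Phi^*g_i(t_0)$ satisfies (\ref{close}). It will be the identity on $\{r\geq2\rho\sqrt{t_0}\}$, where $\rho$ is a large constant.

If this were false, it would fail along a sequence $t_0=t_j\to0$, with $i=i(j)$ as large as we wish. After passing to a subsequence, Proposition \ref{blowup} provides near each singular point almost isometric charts $G$ for $t_0^{-1}g_i(t_0)$ and $G_Y$ for $t_0^{-1}g_Y(t_0)$. On the annulus $\{\rho\sqrt{t_0}\le r\le2\rho\sqrt{t_0}\}$ we have $G^{-1}\circ G_Y-\id=\OO(\rho^{-2})$. For large $\rho$ we can interpolate on this annulus between $G^{-1}\circ G_Y$ inside and the identity outside. This gives a diffeomorphism $\Phi:Y\to M_i$.

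On $\{r\geq\rho\sqrt{t_0}\}$, (\ref{outer}) and Lemma \ref{ref} give
$$|\Phi^*g_i(t_0)-g_Y(t_0)|\le Ct_0/r^2\le C\rho^{-1/2}(t_0S)^{3/4}.$$
We fix $\rho$ so that $C\rho^{-1/2}\le\epsilon_1$. On $\{r\le\rho\sqrt{t_0}\}$ the left side tends to $0$ as $j\to\infty$, while $t_0S\geq c\rho^{-2}$. So (\ref{close}) holds for large $j$, which is a contradiction.

In the same way, Proposition \ref{blowup} shows that for small $t_0$ and large $i$, the parts of $M_i$ and of $Y$ enclosed by each sphere $\{r=\rho\sqrt{t_0}\}$ are standard balls. The first is obtained from the second by replacing a smaller ball with the cap. Hence the cap is a standard ball, which proves (1).

Now let $t_0=t_0(i)\to0$ slowly, and apply Proposition \ref{contract} to $\Phi^*g_i(t_0)$. The resulting Ricci-DeTurck flows converge to $g_Y$ smoothly on compact subsets of $Y\times(0,t_*]$. They differ from $g_i(t)$ by diffeomorphisms $\Phi_{i,t}:Y\to M_i$ with $\Phi_{i,t_0}=\Phi$, generated by vector fields $W_i$ with $|W_i|\le C|\nabla h|$. In particular, $g_i(t)$ exists up to $t_*$. The fields $W_i$ tend to $0$ smoothly on compact subsets of $Y\times(0,t_*]$, and
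$$\int_{t_0}^{t_*}\sup_Y|W_i|\,dt\le Ct_0^{1/4}\to0 .$$
So the maps $\Psi_i=\Phi_{i,t_*}$ converge to the identity locally uniformly on $Y^\circ$, and $\Psi_i^*g_i(t)\to g_Y(t)$ for $t\in(0,t_*]$. The continuous dependence of the smooth Ricci flow on its initial metric extends the existence and the convergence to compact subintervals of $(0,T')$. This proves (2) and (3). \qed

\subsection{Proof of Theorem \ref{main1}}

Let $s_i\to0$. Identifying $\varpi^{-1}(Y^\circ)$ with $Y^\circ$, the metrics $g(s_i)$ on $M$ form a sequence of surgeries, whose caps are the preimages under $\varpi$ of small balls. By Theorem \ref{main2}, there are diffeomorphisms $\Psi_i:Y\to M$ with $\Psi_i^*g(s_i+t)\to g_Y(t)$. They are uniformly bi-Lipschitz, so a subsequence converges to a map $\Psi$ which is an isometry from $(Y,g_Y(t))$ to $(M,g(t))$ for all small $t>0$. In particular, $\Psi$ is a diffeomorphism. We have $\varpi\circ\Psi=\id$ on $Y^\circ$, and so on $Y$ by continuity. Thus $\varpi=\Psi^{-1}$. The equality $g(t)=\varpi^*g_Y(t)$ persists for later times by the uniqueness of the smooth Ricci flow. \qed

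\section{Singular times and further questions}

\noindent{\bf Proof of Theorem \ref{main3}.} The function $\mathcal T$ is always lower semicontinuous. So we only need to prove upper semicontinuity at a K\"ahler metric whose flow $g_X(t)$, $t\in[-T,0)$, becomes singular at $t=0$.

Suppose first that the singularity is non-collapsed. Assume that $g_i(-T)\to g_X(-T)$ and that the flows $g_i(t)$ exist up to a fixed time $\delta>0$. If $t_i\to0^-$ sufficiently slowly, then $(X,g_i(t_i))$ is a sequence of surgeries by Lemma \ref{conical}. Theorem \ref{main2} implies that $X$ is diffeomorphic to $Y$. This is impossible, since their Euler characteristics differ.

Suppose now that the volume tends to zero. Then either $X$ is a del Pezzo surface whose K\"ahler class tends to $0$, or the limiting class is pulled back from a curve under a fibration \cite{SW2}. In both cases, every point of $X$ lies on a compact holomorphic curve of area at most $C|t|$. The singularity is of Type I by \cite{CCHZ, XZ}. We claim that $\min_XR(g_X(t))\to\infty$ as $t\to0$.

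Otherwise $R(p_j,t_j)$ is bounded along a sequence with $t_j\to0$. We rescale by $|t_j|^{-1}$ at $p_j$ and pass to a limit. The limit is an ancient flow, non-collapsed at all scales, with $|\Rm|\le C/|t|$ and $R\geq0$, and $R$ vanishes at a point at $t=-1$. By the strong maximum principle it is Ricci flat for $t\le-1$. It is then static, hence flat, and hence Euclidean. But the rescaled manifolds contain closed minimal surfaces of bounded area through $p_j$. This contradicts the monotonicity formula in large almost Euclidean balls, and the claim is proved.

Given $\epsilon>0$, choose $t<0$ with $\min R(g_X(t))>2/\epsilon$. Every flow with initial metric close to $g_X(-T)$ satisfies the same inequality at time $t$. Since $\Box R\geq R^2/2$, it becomes singular before $t+\epsilon$. \qed

\bigskip

The lower scalar curvature bound enters our proof in Proposition \ref{volume}, where it controls the volume near the singular point at the initial time and the evolution of $I$. We do not know whether it is needed.

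\begin{question}
Does Theorem \ref{main1} hold for all smooth continuations in the sense of Definition \ref{defcont}?
\end{question}

We have also used in an essential way that Cao's expander has nonnegative sectional curvature. This fails for the expanding solitons which model flips, since they contain compact curves on which the canonical class is positive.

\begin{question}
Suppose that the K\"ahler-Ricci flow performs a flip between two projective manifolds. Is its continuation unique among smooth Ricci flows with scalar curvature bounded below?
\end{question}

\end{document}
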